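\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Exact systolic growth and residual girth of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the systolic growth and the residual girth of a finitely generated linear group are each either exponential or equivalent to a power of $n$ with rational exponent. We give a formula for the exponent in terms of the complex Malcev Lie algebra, and show that only finitely many exponents occur below any given bound.
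\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a group generated by a finite symmetric set $S$ containing $1$. Say that a subgroup \emph{avoids} a subset if they have no nontrivial element in common. We study two functions of $n$:
\begin{itemize}
\item the systolic growth $\sigma_\Gamma(n)$, which is the least index of a subgroup avoiding $S^n$ \cite{Gro};
\item the residual girth $\sigma^\triangleleft_\Gamma(n)$, which is the least index of a normal subgroup avoiding $S^n$ \cite{BM}.
\end{itemize}
For a connected Lie group $G$, one defines $\sigma_G$ likewise, with a compact generating set and covolumes of lattices. We write $f\preceq f'$ if $f(n)\le Cf'(Cn)$ for some $C$ and all large $n$, and $f\simeq f'$ if $f\preceq f'\preceq f$. Up to $\simeq$, the choice of generating set is irrelevant.

Bou-Rabee and Cornulier \cite{BC} proved that both functions are at most exponential when $\Gamma$ is linear, and exactly exponential when $\Gamma$ is moreover not virtually nilpotent. In the virtually nilpotent case they are polynomially bounded, but their behavior was known only in special cases. Cornulier showed that the systolic growth is equivalent to the word growth exactly when the Lie algebra is Carnot \cite{C1}, and computed it in several other cases, including one with a non-integral exponent \cite{C2}. Deng and Ni \cite{DN} recently obtained a power law with rational exponent for filiform groups. Bou-Rabee and Studenmund \cite{BS} computed the residual girth of nilpotent groups whose center is commensurable to the last nontrivial term of the lower central series, and gave an upper bound for all nilpotent groups. We determine both functions for all linear groups.

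\begin{thm}\label{main}
Let $\Gamma$ be a finitely generated group that is linear over a field or a product of fields. Then either $\sigma_\Gamma$ and $\sigma_\Gamma^\triangleleft$ are both exponential, or $\Gamma$ is virtually nilpotent and there are rational numbers $\alpha,\alpha^\triangleleft$ such that
\[\sigma_\Gamma(n)\simeq n^{\alpha},\qquad \sigma^\triangleleft_\Gamma(n)\simeq n^{\alpha^\triangleleft}.\]
\end{thm}

The exponential alternative is the theorem of \cite{BC}. What is new is the second alternative, which comes with a formula. Let $\g$ be a complex nilpotent Lie algebra, with lower central series $(\g^a)_{a\ge1}$. Let $\cB_m$ be the set of $v\in\g\otimes\C(t)$ such that, for every $a\ge 1$, the image of $v$ modulo $\g^{a+1}$ has degree $<am$ in $t$.

\begin{thm}\label{nil}
Let $\Gamma$ be finitely generated and virtually nilpotent. Let $\g$ be the complex Malcev Lie algebra of a torsion-free nilpotent normal subgroup of finite index, with $\Gamma$ acting by conjugation.
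\begin{enumerate}
\item We have $\sigma_\Gamma(n)\simeq n^\alpha$, where $\alpha$ is the minimum of
\[\tfrac1m\dim_\C(\g[t]/\Lambda)\]
over all integers $m\ge1$ and all $\C[t]$-subalgebras $\Lambda\subset\g[t]$ avoiding $\cB_m$. This minimum is attained, and hence rational.
\item The same holds for $\sigma_\Gamma^\triangleleft$, with $\Gamma$-invariant ideals in place of subalgebras. If $\Gamma$ is nilpotent, every ideal is $\Gamma$-invariant.
\item If $G$ is a simply connected nilpotent Lie group admitting a lattice, then $\sigma_G$ is also equivalent to a power of $n$. The exponent is rational and depends only on the complexified Lie algebra.
\end{enumerate}
As the groups vary, only finitely many exponents occur below any given bound.
\end{thm}

For finitely generated groups and simply connected nilpotent Lie groups, this gives a positive answer to all three parts of \cite[Question 1.8]{C2}, the first of which was conjectured there. It also gives a negative answer to \cite[Question 1.9]{C2}, which asks whether infinitely many types of systolic growth can lie below one polynomial.

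The exponent is the value of a linear program, and its dual and primal solutions give the lower and upper bounds respectively. The use of Minkowski's theorem along a flag goes back to \cite{C2}. Deng and Ni \cite{DN} combine it with integral semi-invariants, described by boundary divisors, and they build lattices by placing arcs at several primes of a polynomial ring and then specializing. We use these ideas too. Their two bounds concern a prescribed flag and need not match in general. Here the flag is produced by duality, using the uncrossing technique of \cite{EG}. Their appeal to quantitative nondivergence is replaced by a rounding argument for vector bundles on the projective line. This argument borrows from iterated rounding \cite{BF}, and from the use of semistability and ramified covers in \cite{FW}.

The following two examples are worked out in Section \ref{sex}.

\begin{ex}\label{ex1}
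For each $k\ge2$, some torsion-free 3-step nilpotent group has residual girth $\simeq n^{(k+1)(4k+13+1/k)}$. Thus every denominator occurs. Bou-Rabee and Studenmund asked whether the best bound given by \cite[Theorem 2]{BS} is optimal. It is not, since its exponent is an integer.
\end{ex}

\begin{ex}\label{ex2}
There is a simply connected nilpotent Lie group $G$ with $\sigma_G(n)\preceq n^{119}$, all of whose lattices satisfy $\sigma_\Gamma(n)\succeq n^{120}$. This answers \cite[Question 1.10(1)]{C2} negatively. By Theorem \ref{nil}, on the other hand, any two lattices in the same simply connected nilpotent Lie group have equivalent systolic growth, and equivalent residual girth.
\end{ex}

\begin{rem}
Separating one element at a time, rather than a whole ball, leads to the residual finiteness growth. For virtually nilpotent groups, that function is studied in \cite{DMV}.
\end{rem}

\section{Preliminaries on admissible lattices}

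Let $V=\Q^d$, where $d\ge1$, with basis $(e_i)$ and integral weights $w_i\ge1$. Write $V_K$ for its extension to a field $K$. Let $V^a\subset V_\C$ be spanned by the $e_i$ with $w_i\ge a$. For a subspace $U\subset V_\C$, put $w(U)=\sum_{a\ge1}\dim(U\cap V^a)$. Define
\begin{align*}
B_r&=\{v\in V_\R:|v_i|<r^{w_i}\text{ for all }i\},\\
\cB_m&=\{v\in V_{\C(t)}:\deg v_i<mw_i\text{ for all }i\}.
\end{align*}

Fix a finite family $\Omega$ of linear forms on $V$ and multilinear maps $V^j\to V$ (with $j\ge1$), all with integer coefficients. We assume that the group $\Aut(\Omega)\subset\GL_d(\C)$ of elements fixing every member of $\Omega$ preserves each $V^a$. For $g\in\GL_d(K)$, let $\Omega^g$ be the list of coefficients of $\Omega$ in the basis $(ge_i)$. If $R$ is a subring of $K$, we call $gR^d$ an $R$-lattice. It is \emph{admissible} if all entries of $\Omega^g$ lie in $R$, a condition that depends only on the lattice.

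A real function $\delta$ on the subspaces of a vector space is \emph{supermodular} if
\[\delta(U+U')+\delta(U\cap U')\ge\delta(U)+\delta(U')\]
for all $U,U'$, and \emph{submodular} if $-\delta$ is supermodular. For instance, $w$ is supermodular. The maximizers of a supermodular function are stable under sums, so if there is one, there is a largest one.

Let $\cO=\C[[z]]$. A \emph{local lattice} is an $\cO$-lattice $L\subset V_{\C((z))}$. It has \emph{level} $\le N$ if $z^N\cO^d\subset L\subset z^{-N}\cO^d$. In that case we define, for $U\subset V_\C$,
\[\ell_L(U)=\operatorname{rank}_\C\big(U\otimes\cO\to\cO^d/z^NL\big)-N\dim U.\]
This does not depend on $N$, and is submodular in $U$. We abbreviate $\ell_L(V_\C)$ to $\ell_L(V)$.

Consider a chain $0\ne U_1\subsetneq\dots\subsetneq U_s=V_\C$, with stabilizer $P\subset\GL_d$. For $g\in P$ put $c_i(g)=\det(g|_{U_i})$, and for $\beta\in\Z^s$ put $\chi_\beta=\prod c_i^{\beta_i}$. Every local lattice can be written $L=g\cO^d$ with $g\in P(\C((z)))$, and then $\ell_L(U_i)=\ord_z c_i(g)$. Call $\chi_\beta$ \emph{integral} if it is integral over the subalgebra of $\C[P]$ generated by the entries of $g\mapsto\Omega^g$. Since $\cO$ is integrally closed,
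\begin{equation}\label{val}
\chi_\beta\text{ integral}\ \Longrightarrow\ \sum_i\beta_i\,\ell_L(U_i)\ge0\text{ for all admissible }L.
\end{equation}
Here is a uniform converse. Compare \cite[Theorem 1.4]{DN} for a fixed Lie algebra and flag.

\begin{lem}\label{cone}
There are an integer $N\ge1$ and a finite set $\mathcal A$ of integer vectors, depending only on $d$ and on the number and arities of the members of $\Omega$, with the following property. For every chain as above, there is $A\subset\mathcal A\cap\Z^s$ such that
\begin{enumerate}
\item[(i)] every $a\in A$ equals $(\ell_L(U_i))_i$ for some admissible local lattice $L$ of level $\le N$;
\item[(ii)] $\chi_\beta$ is integral whenever $\beta\cdot a\ge0$ for all $a\in A$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof we allow $\Omega$ to have arbitrary complex coefficients; the weights play no role. After a change of basis, the chain is one of finitely many coordinate chains. So we may fix the chain, and regard $\Omega$ as a point of an affine space $\mathbf A^p$.

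First fix $\Omega$. Embed $P$ as a dense open subset of a projective variety $\overline P$. Let $Y$ be the normalization of the closure in $\overline P\times\mathbf A^p$ of the graph of $g\mapsto\Omega^g$. Then $Y$ contains $P$ as a dense open subset and is proper over $\mathbf A^p$. Hence every regular function on $Y$ is integral over the algebra generated by the entries of $\Omega^g$. Let $A$ consist of the vectors $(\ord_\Delta c_i)_i$, where $\Delta$ ranges over the prime divisors of $Y$ contained in $Y\smallsetminus P$. Since $Y$ is normal, (ii) holds.

A formal arc transverse to $\Delta$ at a general point is an element $g\in P(\C((z)))$ such that $g\cO^d$ is admissible and $\ord_z c_i(g)=\ord_\Delta c_i$. This gives (i), for some $N$ depending on $\Omega$. Truncating at a high order, we may assume that the entries of $g$ are Laurent polynomials.

To obtain uniformity, let $Z\subset\mathbf A^p$ be irreducible, closed and defined over $\overline\Q$. Apply the above to a point $\Omega_0\in Z(\C)$ that is generic over $\overline\Q$, obtaining $A$ and $N$. By Gordan's lemma, the monoid of those $\beta$ with $\beta\cdot a\ge0$ for all $a\in A$ is finitely generated. Consider the set of $\Omega$ such that (i) is witnessed by Laurent polynomial matrices, and the generators of this monoid satisfy equations of integral dependence, with the same bounds on all degrees as for $\Omega_0$. By Chevalley's theorem this set is constructible and defined over $\Q$. It contains $\Omega_0$, hence a dense open subset of $Z$ defined over $\overline\Q$. On that subset the same $A$ and $N$ work. We conclude by Noetherian induction.
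\end{proof}

\begin{lem}\label{round}
Let $\delta,\delta'$ be supermodular functions on the subspaces of a finite-dimensional vector space $W$. Assume that they are bounded above, take values in $\frac1D\Z$ for some integer $D\ge 1$, and vanish on a chain $0=U_0\subsetneq\dots\subsetneq U_q$. Suppose that $\delta\le0$ and that $\delta'$ takes a positive value. Then, for some rational $\lambda\ge0$, the function $\delta+\lambda\delta'$ is $\le0$ and vanishes on a longer chain.
\end{lem}

\begin{proof}
Put $U_{q+1}=W$, and call $U$ intermediate if $U_i\subset U\subset U_{i+1}$ for some $0\le i\le q$. Let $\epsilon$ be supermodular, zero on $U_0,\dots,U_q$, and $\le0$ on intermediate subspaces. For every $U$ and $0\le i\le q$,
\[\epsilon(U\cap U_{i+1})\le\epsilon(U\cap U_i)+\epsilon\big((U\cap U_{i+1})+U_i\big)\le\epsilon(U\cap U_i).\]
Hence $\epsilon\le0$ everywhere.

It follows that $\delta'(U)>0$ for some intermediate $U$. Let $\lambda$ be the minimum of $-\delta(U)/\delta'(U)$ over all such $U$. It is attained, because $\delta'$ takes finitely many positive values and $-\delta$ takes values in $\frac1D\Z_{\ge0}$. Then $\delta+\lambda\delta'$ is $\le0$ on intermediate subspaces, hence everywhere. It vanishes on a subspace attaining the minimum. That subspace is not in the chain, since $\delta'$ is positive on it, and it can be inserted into the chain.
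\end{proof}

\section{The exponent and the lower bound}

Fix $N$ as in Lemma \ref{cone}. The admissible local lattices of level $\le N$ form a closed subset, defined over $\Q$, of a finite union of Grassmannians of $z^{-N}\cO^d/z^N\cO^d$. For each of its irreducible components $X$, put
\[\ell_X(U)=\max_{L\in X}\ell_L(U).\]
By semicontinuity of the rank, the maximum is attained on a dense open subset of $X$. So $\ell_X$ is submodular. It is also bounded and integer-valued, and $\ell_L(V)=\ell_X(V)$ for all $L\in X$.

We define $\alpha$ as the value of the linear program
\begin{equation}\label{LP}
\min\Big\{\sum_X\nu_X\ell_X(V)\ :\ \nu_X\ge0,\quad\sum_X\nu_X\ell_X(U)\ge w(U)\text{ for all }U\subset V_\C\Big\}.
\end{equation}
There are finitely many distinct constraints, and their coefficients are integers. The program is feasible, because $L=z\cO^d$ is admissible and has $\ell_L=\dim$. Thus $\alpha$ is rational, $\alpha\ge w(V)\ge d$, and there is a rational optimal solution.

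\begin{prop}\label{dual}
There are a chain $0\ne U_1\subsetneq\dots\subsetneq U_s=V_\C$ of $\Aut(\Omega)$-invariant subspaces defined over $\Q$, rational numbers $y_i\ge0$ and an integer $e\ge1$ such that
\[\sum y_iw(U_i)=\alpha,\qquad\text{and}\qquad\chi=c_s^{e}\prod c_i^{-ey_i}\ \text{ is an integral character of }P.\]
Moreover, if $d$, the weights, and the number and arities of the members of $\Omega$ are bounded, then $\alpha$ takes finitely many values.
\end{prop}

\begin{proof}
By duality, $\alpha$ is the maximum of $\sum y_Uw(U)$ over finitely supported families $y_U\ge0$, indexed by the nonzero subspaces, such that
\begin{equation}\label{feas}
\sum_Uy_U\ell_X(U)\le\ell_X(V)\quad\text{for all }X.
\end{equation}
Call an optimal $y$ \emph{extremal} if it maximizes $\sum y_U(\dim U)^2$ among optimal solutions. Group the subspaces into finitely many classes according to the values of $\dim$, $w$ and the $\ell_X$. The total masses that optimal solutions give to the classes form a rational polytope, which is bounded because $w(U)\ge1$. So there is a rational extremal solution.

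Suppose that an extremal $y$ is positive on two incomparable subspaces $U,U'$. Move a small equal mass from $U$ and $U'$ to $U+U'$ and $U\cap U'$, discarding any mass on $0$. This preserves \eqref{feas}, does not decrease $\sum y_Uw(U)$, and increases $\sum y_U(\dim U)^2$, which is impossible. So the support of $y$ is a chain. Extremal solutions form a convex set, so the union of all their supports is also a chain. It is preserved by $\Aut(\Omega)$ and by the field automorphisms of $\C$. Hence so is each of its members, which is therefore defined over $\Q$. Add $V_\C$ to this chain if necessary, and let $(y_i)$ be a rational extremal solution.

Take $A$ as in Lemma \ref{cone} for this chain. By (i) and \eqref{feas}, we have $\sum y_ia_i\le a_s$ for all $a\in A$. By (ii), $\chi$ is integral when $e$ is a common denominator of the $y_i$. Conversely, any rational $y\ge0$ satisfying these inequalities satisfies \eqref{feas}, by (ii) and \eqref{val}. So $\alpha$ is the maximum of $\sum y_iw(U_i)$ subject to them. It is thus determined by $A$ and the integers $w(U_i)$, which proves the last assertion.
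\end{proof}

\begin{prop}\label{lower}
\begin{enumerate}
\item[(a)] There is $c>0$ such that, for all $r\ge1$, every admissible $\Z$-lattice in $V_\R$ avoiding $B_r$ has covolume $\ge cr^\alpha$.
\item[(b)] If $g\in\GL_d(\C(t))$ and $g\C[t]^d$ is admissible and avoids $\cB_m$, then $\deg\det g\ge m\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the notation of Proposition \ref{dual}.

(a) Let $\Lambda=g\Z^d$ be such a lattice, and let $\tau$ be a field automorphism of $\C$. Since $\Omega^{\tau(g)}=\tau(\Omega^g)=\Omega^g$, we have $\tau(g)=h_\tau g$ with $h_\tau\in\Aut(\Omega)$. It follows that $\tau(g^{-1}U_i)=g^{-1}U_i$. So the subspaces $g^{-1}U_i$ are defined over $\Q$. After changing the basis of $\Lambda$, we may therefore assume that $g\in P(\R)$.

The character $\chi$ satisfies a monic equation whose coefficients are polynomials in $\Omega^g$. These polynomials can be chosen over $\Q$, because their coefficients solve a linear system defined over $\Q$. If $D$ is a common denominator of these coefficients, then $D\chi(g)$ is a nonzero algebraic integer. The same equation shows that $\chi$ takes finitely many values on the group $\Aut(\Omega)$, so $\chi(h_\tau)$ is a root of unity. Since $\tau(\chi(g))=\chi(h_\tau)\chi(g)$, all conjugates of $D\chi(g)$ have the same modulus. Hence $|\chi(g)|\ge1/D$.

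The covolume of $\Lambda\cap U_i$ in $U_i\cap V_\R$ is a fixed multiple of $|c_i(g)|$. Using a basis of $U_i$ adapted to the filtration $(V^a)$, we see that $B_r\cap U_i$ has volume at least a constant times $r^{w(U_i)}$. Minkowski's theorem gives $|c_i(g)|\ge c'r^{w(U_i)}$, with $c'>0$ fixed. Therefore
\[\covol\Lambda=|c_s(g)|\ge D^{-1/e}\prod|c_i(g)|^{y_i}\ge cr^\alpha.\]

(b) Change the basis so that $g\in P(\C(t))$. Then $\chi(g)$ is integral over $\C[t]$, so it is a nonzero polynomial and $\deg\chi(g)\ge0$. Extend the lattice to a vector bundle on $\mathbf P^1$ by taking $(t^{mw_i}e_i)$ as a basis at infinity. The subbundle defined by $U_i$ has degree $mw(U_i)-\deg c_i(g)$. It has no nonzero section vanishing at infinity, so its degree is $\le0$ by Riemann--Roch. Thus $\deg c_s(g)\ge\sum y_i\deg c_i(g)\ge m\alpha$.
\end{proof}

\section{The upper bound}

Write $F=\overline\Q$. We first replace the components $X$ by individual lattices.

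\begin{lem}\label{types}
There are a finite Galois-stable set $J$ of admissible local lattices defined over $F$, and a Galois-invariant family of rational numbers $\nu_L\ge0$ $(L\in J)$, such that
\[\sum\nu_L\le1,\qquad\sum\nu_L\ell_L(V)=\alpha,\qquad\sum\nu_L\ell_L(U)\ge w(U)\ \text{ for all }U\subset V_F.\]
\end{lem}

\begin{proof}
Consider the functions on subspaces of $V_F$ of the form
\[\delta=w-\sum\nu_X\ell_X-\sum\nu_L\ell_L\]
that satisfy $\delta\le0$ and $\delta(V)=w(V)-\alpha$. Here the sums are finite, the coefficients are non-negative rationals, and the $L$ are admissible and defined over $F$. Such functions exist by \eqref{LP}. Choose one that vanishes on a chain of the greatest possible length.

Since $X(F)$ is dense in $X$, there is $L_X\in X(F)$ such that $\ell_{L_X}=\ell_X$ on this chain. Let $\delta'$ be obtained from $\delta$ by replacing each $\ell_X$ with $\ell_{L_X}$. If $\delta'$ took a positive value, Lemma \ref{round} would give a function $(\delta+\lambda\delta')/(1+\lambda)$ contradicting the choice of $\delta$. So $\delta'\le0$, which gives the last two conditions.

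Averaging over Galois conjugates makes the family invariant. Finally, the substitution $z\mapsto z^j$ in a basis of $L$ preserves admissibility and multiplies $\ell_L$ by $j$. Applying it for large $j$ and dividing each $\nu_L$ by $j$, we obtain $\sum\nu_L\le1$.
\end{proof}

Fix $J$ and $\nu$, and let $N'\ge1$ bound the levels of the members of $J$. A \emph{configuration} $E$ of \emph{height} $m\ge1$ consists of finitely many distinct marked points $x\in F$, each endowed with a \emph{type} $L\in J$ and a \emph{chart} $\eta\in F[[z]]$ with $\eta(0)=x$ and $\eta'(0)\ne0$. Let $\Lambda_E$ be the set of $v\in V_{F(t)}$ that are regular at all unmarked points of $F$ and satisfy $v(\eta(z))\in L$ at each marked point. This is an $F[t]$-lattice. It is admissible, because it is so locally at every point.

Extend $\Lambda_E$ to a vector bundle on $\mathbf P^1_F$, also denoted by $E$, with basis $(t^{mw_i}e_i)$ at infinity. For a subspace $U\subset V_{F(t)}$, let $\deg_EU$ be the degree of the saturated subbundle $E_U$ with generic fiber $U$. If $\dim U=j$ and $u$ spans $\bigwedge^jU$, then
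\begin{equation}\label{deg}
\deg_EU=\sum_{x\in\mathbf P^1}\ord_{E,x}(u),
\end{equation}
where $u$ is viewed as a rational section of $\bigwedge^jE$. The function $\deg_E$ is integer-valued and bounded above. It is supermodular, because $E_U\oplus E_{U'}\to E_{U+U'}$ has kernel $E_{U\cap U'}$ and torsion cokernel. If $U$ is constant, that is, defined over $F$, then \eqref{deg} gives
\[\deg_EU=mw(U)-\sum\ell_L(U),\]
where $L$ runs over the types of the marked points, with multiplicity.

A \emph{mixture} is a finite list of configurations of the same height $m$, with repetitions allowed, in which the average number of points of type $L$ is $m\nu_L$ for every $L\in J$. Its \emph{degree} is the average of the functions $\deg_E$. A rational convex combination of the degrees of two mixtures of the same height is again the degree of a mixture.

\begin{lem}\label{mix}
Some mixture has degree $\le0$ on all subspaces of $V_{F(t)}$.
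\end{lem}

\begin{proof}
Let $n>C=w(V)+N'd$. We use configurations of height $1$. For each $L\in J$ and each $n$-th root of unity $\zeta$, give proportion $\nu_L/n$ to the configuration whose only marked point is $0$, with type $L$ and chart $\zeta z$. Give the remaining proportion to the configuration with no marked point. The degree $\delta$ of this mixture is invariant under all substitutions $t\mapsto\zeta t$. So its largest maximizer $U$ is invariant too, and is therefore defined over $F(t^n)$.

Choose Pl\"ucker coordinates of $U$ that are coprime polynomials in $t^n$. If $U$ is not constant, one of them has degree $\ge n$, so $U$ has degree $\le-n$ in the trivial bundle. The modifications at $0$ and $\infty$ increase this by at most $C$. Then $\delta(U)<0=\delta(0)$, a contradiction. So $U$ is constant, and $\delta(U)=w(U)-\sum\nu_L\ell_L(U)\le0$.
\end{proof}

\begin{lem}\label{pure}
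There is a configuration $E$, of some height $m$, that has exactly $m\nu_L$ points of type $L$ for each $L\in J$ and satisfies $\deg_E\le0$.
\end{lem}

\begin{proof}
Among all mixtures of degree $\delta\le0$, of any height, choose one whose degree vanishes on a chain of the greatest possible length. Call it $E_1,\dots,E_n$, and let $m$ be its height. Let $\Sigma$ be the set of points marked in some $E_i$. Put $\phi(t)=t^n+c$ with $c\in F\smallsetminus\Sigma$, so that $\phi$ is unramified over $\Sigma$.

The bundle $\phi^*E_i$ is a configuration of height $mn$. Its marked points are the preimages of those of $E_i$, with the same types and the lifted charts. These $n$ configurations form a mixture, whose degree $\delta^*$ satisfies $\delta^*(\phi^*U)=n\delta(U)$. The function $\delta^*$ is invariant under the Galois group of $F(t)/F(\phi)$, so its largest maximizer has the form $\phi^*U$. Hence $\delta^*\le0$.

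We now define a single configuration $E$ of height $mn$. For each $x\in\Sigma$, number the preimages of $x$ as $x_1,\dots,x_n$. At $x_i$, give $E$ the marking of $\phi^*E_i$ at that point, if there is one. Mark no other points. Then $E$ has $mn\nu_L$ points of type $L$.

Compute $\deg_E(\phi^*U)$ by \eqref{deg}. The fiber over $x\in\Sigma$ contributes $\sum_i\ord_{E_i,x}(u)$. At any other point $x$, including $\infty$, all the $E_i$ agree, and the fiber contributes $n\ord_{E_1,x}(u)$, which is the same expression. Therefore
\[\deg_E(\phi^*U)=\sum_i\deg_{E_i}U=n\delta(U).\]
So $\delta^*$ and $\deg_E$ both vanish on the pullback of our chain. If $\deg_E$ took a positive value, Lemma \ref{round} would give a mixture whose degree $(\delta^*+\lambda\deg_E)/(1+\lambda)$ is $\le0$ and vanishes on a longer chain. Hence $\deg_E\le0$.
\end{proof}

\begin{prop}\label{poly}
There are $m\ge1$ and $g\in\GL_d(\Q(t))$ such that $g\C[t]^d$ is admissible, avoids $\cB_m$, and satisfies $\deg\det g=m\alpha$.
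\end{prop}

\begin{proof}
Take $E$ and $m$ as in Lemma \ref{pure}, and put $m_L=m\nu_L$. A nonzero element of $\Lambda_E\cap\cB_m$ would span a line subbundle of positive degree. So $\Lambda_E$ avoids $\cB_m$. It remains to descend to $\Q$.

The charts only matter modulo $z^{2N'+1}$. So the configurations of height $m$ with $m_L$ points of each type $L$ are parametrized by an open subset of the $F$-vector space $T$ of tuples $(\eta_{L,j})_{L\in J,\,1\le j\le m_L}$ of polynomials of degree $\le2N'$. Put $Q(t)=\prod(t-\eta_{L,j}(0))$. The elements of $\Lambda_E\cap\cB_m$ are the vectors $v/Q^{N'}$, where $v$ is a polynomial vector with
\[\deg v_i<mw_i+N'\deg Q\ \text{ for all }i,\qquad v(\eta_{L,j}(z))\in z^{N'}L\ \text{ for all }L,j.\]
This is a finite linear system in $v$, whose coefficients are polynomial functions on $T$. The configurations for which it has only the zero solution thus form a nonempty open subset of $T$.

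The Galois group of $F/\Q$ acts continuously and semilinearly on $T$, by $(\tau\eta)_{\tau L,j}=\tau(\eta_{L,j})$. By Galois descent, its fixed points form a $\Q$-structure on $T$, so they are Zariski dense. Choose a fixed point in our open subset. The corresponding lattice is Galois-invariant, so it has a basis $g\in\GL_d(\Q(t))$. Summing the orders of $\det g$ at the marked points gives $\deg\det g=\sum m_L\ell_L(V)=m\alpha$. The linear system still has only the zero solution over $\C$.
\end{proof}

\begin{cor}\label{upper}
There is $C$ such that, for every $r\ge1$, some admissible $\Z$-lattice in $V$ avoids $B_r$ and has covolume $\le Cr^\alpha$.
\end{cor}

\begin{proof}
Take $g$ and $m$ as in Proposition \ref{poly}. By the Birkhoff factorization, after multiplying $g$ on the right by an element of $\GL_d(\Q[t])$, we have
\[\diag(t^{-mw_i})\,g(t)=h(t)\diag(t^{a_j}),\]
with $h$ regular and invertible at infinity. No column of $g$ lies in $\cB_m$, so all $a_j\ge0$. For a large integer $q$, put $\Lambda_q=g(q)\Z^d$. Its covolume is $O(q^{m\alpha})$. Since $h(q)$ converges to an invertible matrix, every nonzero $v\in\Lambda_q$ satisfies $\max_i|v_i|q^{-mw_i}\ge c$, with $c>0$ fixed. So $\Lambda_q$ avoids $B_r$ for some $q=O(r^{1/m})$.

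We now clear denominators. Let $\mathcal R\subset\Mat_d(\Z)$ be the unital ring generated by the endomorphisms $V\to V$ in $\Omega$. It is finitely generated as an additive group, and $g^{-1}\mathcal Rg\subset\Mat_d(\Q[t])$. Choose $D\ge1$ such that $g^{-1}\mathcal Rg$ and $\Omega^g$ have entries in $\frac1D\Z[t]$. Then $\Lambda'=D^3\mathcal R\Lambda_q$ satisfies $D^3\Lambda_q\subset\Lambda'\subset D^2\Lambda_q$. It is stable under $\mathcal R$, and the linear forms in $\Omega$ are integral on it. A map of arity $j\ge2$ in $\Omega$ sends it into $D^{2j-1}\Lambda_q\subset\Lambda'$. So $\Lambda'$ is admissible, and it has bounded index in $\Lambda_q$.
\end{proof}

\section{Conclusion of the proof}

Let $G$ be a simply connected nilpotent Lie group of dimension $d$. We identify it with its Lie algebra $\g_\R$ by the exponential map, so that Lebesgue measure is a Haar measure. A \emph{Lie lattice} is an additive lattice closed under the bracket. If $H$ is a lattice of $G$, let $\widehat H$ be the Lie ring it generates. The next lemma is a version of the folklore statement \cite[Lemma 4.1]{C2}.

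\begin{lem}\label{malcev}
There is an integer $M\ge1$ with the following properties.
\begin{enumerate}
\item[(i)] For every Lie lattice $\Lambda$, the set $M\Lambda$ is a lattice of $G$, of covolume $M^d\covol\Lambda$.
\item[(ii)] For every lattice $H$ of $G$, the ring $\widehat H$ is a Lie lattice, $M\widehat H\subset H$, and $\covol\widehat H\le\covol H$.
\end{enumerate}
\end{lem}

\begin{proof}
If $M$ is divisible by the denominators of the Baker--Campbell--Hausdorff formula up to degree $d$, then $M\Lambda$ is a discrete cocompact subgroup.

Let $\Phi$ be the free nilpotent group of rank $d$ and class $d$, inside its Malcev Lie algebra. By Malcev theory \cite[Chapter 6]{Se}, $\widehat\Phi$ is an additive lattice, and $\Phi$ contains $M\widehat\Phi$ for some $M$. Since $H$ is generated by $d$ elements, some homomorphism of Lie algebras maps $\Phi$ onto $H$, and hence $\widehat\Phi$ onto $\widehat H$. So $M\widehat H\subset H\subset\widehat H$, and $\widehat H$ is a lattice.

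Finally, for Lie lattices and for lattices of $G$ alike, the covolume is the product of the covolumes of the induced lattices in the quotients $\g_\R^a/\g_\R^{a+1}$. This gives both assertions on covolumes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
We may assume that the groups are infinite. Let $\Gamma_0$ be the given subgroup of finite index in $\Gamma$, and $G$ its real Malcev completion. In case (3), let $\Gamma_0$ be any lattice of $G$. Choose a basis $(e_i)$ of $\widehat\Gamma_0$ adapted to the lower central series, with $e_i\in\g^{w_i}\smallsetminus\g^{w_i+1}$. Thus $\widehat\Gamma_0=\Z^d$ and $V^a=\g^a$, and the two definitions of $\cB_m$ agree. By Guivarc'h's estimates \cite{Gui}, there is $C$ such that, for all $n\ge1$, the $n$-ball of $G$ lies in $B_{Cn}$ and $B_n$ lies in the $Cn$-ball of $G$. The same holds for the balls of $\Gamma$, after intersecting everything with $\Gamma_0$.

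In the three cases of the theorem, we let $\Omega$ consist of
\begin{enumerate}
\item the bracket and the $d$ coordinate forms;
\item the same, together with a $\Z$-basis of the subring of $\Mat_d(\Z)$ generated by the action of $\Gamma$;
\item the bracket alone.
\end{enumerate}
The group $\Aut(\Omega)$ is trivial in the first two cases and equals $\Aut(\g)$ in the third, so it preserves the filtration. The admissible $\Z$-lattices in $V_\R$ are, respectively, the Lie lattices contained in $\Z^d$, the $\Gamma$-invariant ones among them, and all Lie lattices. Let $\alpha$ be the value of \eqref{LP}.

Intersecting a subgroup of $\Gamma$ with $\Gamma_0$ preserves normality and changes the index by a bounded factor. So in cases (1) and (2) we need only consider subgroups of $\Gamma_0$, whose index is proportional to their covolume.

Let $H$ be a subgroup of the relevant kind avoiding the $n$-ball. Then $M\widehat H$ is admissible, avoids $B_{n/C}$, and has covolume $\le M^d\covol H$. By Proposition \ref{lower}(a), $\covol H\succeq n^\alpha$. Conversely, Corollary \ref{upper} gives an admissible $\Lambda$ of covolume $O(n^\alpha)$ avoiding $B_{Cn}$. Then $M\Lambda$ is a lattice of $G$ avoiding the $n$-ball. In cases (1) and (2) it lies in $M\widehat\Gamma_0\subset\Gamma_0$, and in case (2) it is normal in $\Gamma$. So in each case the function is $\simeq n^\alpha$.

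By Propositions \ref{lower}(b) and \ref{poly}, $\alpha$ is the minimum of $\frac1m\deg\det g$ over all $m$ and all admissible lattices $g\C[t]^d$ avoiding $\cB_m$. In case (3), this depends only on $\g$. In case (1), these lattices are subalgebras of finite codimension in $\g[t]$, and $\deg\det g$ is the codimension. In case (2), they are in addition $\Gamma$-invariant. A $\C[t]$-submodule is invariant under the unipotent group $\mathrm{Ad}(\Gamma_0)$ if and only if it is invariant under $\mathrm{ad}(\g)$, so we obtain exactly the $\Gamma$-invariant ideals. If $\Gamma$ is nilpotent, it acts by elements of $\exp\mathrm{ad}(\g)$, which preserve all ideals.

Finally, $w_i\le d\le\alpha$, and $\Omega$ has at most $d^2+d+1$ members, of arity at most $2$. So the finiteness assertion follows from Proposition \ref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Gamma$ is not virtually nilpotent, both functions are exponential by \cite[Theorem 1.1]{BC}. Otherwise, apply Theorem \ref{nil}.
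\end{proof}

\section{Computation of the examples}\label{sex}

\begin{proof}[Proof of Example \ref{ex1}]
Let $i,j$ range over $\{0,\dots,k\}$. Let $\g$ have basis $a_i$, $u_j$, $v_j$, $v'_j$, together with $x_{ij}$ and $z_{ij}$ for $i\ne j$. The nonzero brackets are
\[[a_i,x_{ij}]=z_{ij},\qquad[u_j,v_j]=v'_j,\qquad[u_j,v'_j]=y_j:=\sum_{i\ne j}z_{ij}.\]
This Lie algebra is defined over $\Q$ and has dimension $(k+1)(2k+4)$. The $z_{ij}$ span a central subspace $Z\subset\g^2$, and the $y_j$ form a basis of $\g^3$. So $w(Z)=(k+1)(2k+1)$. We apply Theorem \ref{nil}(2) to the corresponding torsion-free nilpotent groups.

Put $Q_j=\prod_{i\ne j}(t-i)$. Let $I'$ be the ideal of $\g[t]$ spanned over $\C[t]$ by
\[(t-i)a_i,\quad(t-i)x_{ij},\quad(t-i)z_{ij},\quad Q_ju_j,\quad Q_jv_j,\quad Q_jv'_j.\]
An element of $t^{2k}I'\cap\cB_k$ vanishes modulo $\g^3$. So it equals $t^{2k}\sum p_jy_j$, with $\deg p_j<k$ and $Q_j\mid p_j$, and is therefore zero. The codimension of $t^{2k}I'$ is
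\[2k\dim\g+(k+1)(2k+1)+3k(k+1)=k(k+1)(4k+13+1/k).\]
This gives the upper bound.

Conversely, let $I$ be an ideal of finite codimension avoiding $\cB_m$. For $U\subset\g$, let $\ell(U)$ be the codimension of $I\cap U[t]$ in $U[t]$. Then $\ell(U)\ge\dim(\cB_m\cap U[t])=mw(U)$. Let $Z_i$ be the span of the $z_{ij}$ with $i$ fixed. The coordinates modulo $Z$ of an element of $I$ satisfy the following conditions, which concern disjoint sets of coordinates.
\begin{itemize}
\item The coordinates $\xi_{ij}$ along the $x_{ij}$ satisfy $\sum_j\xi_{ij}z_{ij}\in I$. For each $i$, this has codimension $\ell(Z_i)$.
\item The coordinate along $a_i$ annihilates the $k$-generated module $Z_i[t]/(I\cap Z_i[t])$. This has codimension $\ge\ell(Z_i)/k$.
\item The coordinates $p,q,q'$ along $u_j,v_j,v'_j$ satisfy $py_j\in I$ and $qv'_j+q'y_j\in I$, and hence $qy_j\in I$. This has codimension $\ge3\ell(\C y_j)\ge9m$.
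\end{itemize}
Since $\sum\ell(Z_i)\ge\ell(Z)\ge mw(Z)$, the codimension of $I$ is at least
\[(2+1/k)\,mw(Z)+9m(k+1)=m(k+1)(4k+13+1/k).\qedhere\]
\end{proof}

\begin{proof}[Proof of Example \ref{ex2}]
Let $\g_\R$ have basis $e_1,\dots,e_7$, $z$, and $a_i,x_i,y_i$ for $1\le i\le19$. The nonzero brackets are
\[[e_1,e_j]=e_{j+1}\ \ (2\le j\le6),\qquad[a_i,y_i]=e_7,\qquad[a_i,x_i]=z.\]
The weight of $e_j$ is $j-1$ for $j\ge2$, that of $z$ is $2$, and all other weights are $1$. For $r\ge1$, the vectors
\[re_1,\quad r^{j-1}e_j\ (j\ge2),\quad r^3a_i,\quad r^3y_i,\quad r^{-1}x_i+\sqrt2\,r^3y_i,\quad r^2z+\sqrt2\,r^6e_7\]
span a Lie lattice of covolume $r^{1+21+5\cdot19+2}=r^{119}$.

Consider a vector of this lattice lying in $B_{r/2}$. Its coordinates along $x_i,y_i$ are $p/r$ and $(p\sqrt2+q)r^3$, with $p,q\in\Z$. So $|p|<r^2/2$ and $|p\sqrt2+q|<r^{-2}/2$. If $p\ne0$, then $|2p^2-q^2|\ge1$ gives $|p|\,|p\sqrt2+q|\ge1/4$, a contradiction. So $p=q=0$. The coordinate along $z$, and then all other coordinates, vanish by size. By Lemma \ref{malcev}, $\sigma_G(n)\preceq n^{119}$.

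Now let $\Lambda\subset\g[t]$ be a subalgebra of finite codimension avoiding $\cB_m$. Its intersection with $\C[t]e_7$ is generated by $fe_7$, for a polynomial $f$ of degree $\ge6m$. Let $\mathfrak h$ be the Heisenberg subalgebra spanned by $e_7$ and the $a_i,y_i$. On the image of $\Lambda\cap\mathfrak h[t]$ in $\C[t]^{38}$, the symplectic form is divisible by $f$. Taking Pfaffians shows that this image has codimension $\ge19\deg f$. So $\Lambda\cap\mathfrak h[t]$ has codimension $\ge120m$ in $\mathfrak h[t]$, and a fortiori $\Lambda$ has codimension $\ge120m$ in $\g[t]$. We conclude by Theorem \ref{nil}(1).
\end{proof}

\begin{rem}
By Corollary \ref{upper}, the Lie lattices realizing $\sigma_G$ can be found in any prescribed rational form $\g_\Q$. Example \ref{ex2} therefore shows that, to compute $\sigma_\Gamma$, one must require Lie lattices to lie in a fixed lattice, and not merely in $\g_\Q$. The reduction recalled in \cite[\S2.2]{DN}, where it is attributed to \cite[Proposition 4.5]{C2}, omits this requirement. We have not used it.
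\end{rem}

\end{document}
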